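# Finite-time blow-up for hyperbolic nonlinear Schrödinger equations

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct $H^\infty$ solutions that blow up in finite time for the cubic hyperbolic Schrödinger equation
$$iu_t+u_{x_1x_1}+u_{x_2x_2}-u_{x_3x_3}+|u|^2u=0\quad\text{on }\mathbb R^3,$$
and for the quintic hyperbolic Schrödinger equation on $\mathbb R^2$. We also determine their exact blow-up rate in $L^\infty$. The proof localizes a lower-dimensional log-log singularity in the remaining directions, whatever the sign of the dispersion in those directions.

## 1. Introduction

Wang [W] proved sharp local well-posedness for the cubic hyperbolic Schrödinger equation on $\mathbb T^2$. He identified the main obstacle to a global theory: the conserved energy is indefinite. The same obstacle is present on $\mathbb R^n$, where the indefinite signature also defeats the virial proof of blow-up. This leaves a basic question: *can a smooth, finite-energy solution of a hyperbolic nonlinear Schrödinger equation on $\mathbb R^n$ become singular?*

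The best-known instance is
$$iu_t+u_{x_1x_1}+u_{x_2x_2}-u_{x_3x_3}+|u|^2u=0\quad\text{on }\mathbb R^3, \tag{1.1}$$
which describes optical pulses in a medium with normal dispersion. Formal and numerical studies indicate that the third direction arrests collapse by splitting the pulse [FMP, SS]. See Saut and Wang [SW] for a survey.

**Previous results.**

- The local theory on $\mathbb R^n$ is due to Ghidaglia and Saut [GS]. Correia and Figueira [CF] studied special solutions outside $H^1$.
- For the two-dimensional cubic equation, small-mass global well-posedness is known on $\mathbb R\times\mathbb T$ [DFZ] and on certain irrational tori [LSW]. Norm inflation is known on $\mathbb T^2$ [ShW].
- A lower-dimensional blow-up solution can be extended as a constant in the other variables. This gives blow-up on tori, but has infinite mass on $\mathbb R^n$.
- For elliptic equations, lower-dimensional singularities have been bent into rings [R, HR, Z]. This relies on a rotation symmetry that has no counterpart for the $x_3$ direction of (1.1).
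- Ozawa's explicit singular solution [O] concerns the nonlocal Davey–Stewartson system.

To my knowledge, no finite-energy blow-up solution on $\mathbb R^n$ was known for any hyperbolic equation with nonlinearity $\pm|u|^{p-1}u$.

Let $d\in\{1,2\}$ and $p=1+4/d$. Let $Q$ be the positive radial ground state of $\Delta Q-Q+Q^p=0$ on $\mathbb R^d$.

**Theorem 1.** *Let $m\ge1$ and $\mathcal P=\sum_{i,j=1}^m a_{ij}\partial_{z_i}\partial_{z_j}$, with arbitrary real constants $a_{ij}$. Let $E\subset\mathbb R^m$ be nonempty and compact. There are $T>0$ and a solution $u\in C^\infty([0,T);H^\infty(\mathbb R^d_x\times\mathbb R^m_z))$ of*
$$i\partial_tu+\Delta_xu+\mathcal Pu+|u|^{p-1}u=0$$
*such that, as $t\uparrow T$,*
$$\|u(t)\|_{L^\infty}\sim Q(0)\Big(\frac{\log|\log(T-t)|}{2\pi(T-t)}\Big)^{d/4},\qquad \|\nabla u(t)\|_{L^2}^2\gtrsim\frac{1}{(T-t)|\log(T-t)|^{m}} .$$
*Moreover, $\|u(t,\cdot,z)\|_{L^\infty_x}$ tends to infinity for $z\in E$ and stays bounded for $z\notin E$.*

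**Corollary 2.** *Finite-time blow-up from $H^\infty$ data occurs for:*

1. *equation (1.1), and every cubic equation on $\mathbb R^n$, $n\geq 3$, with at least two focusing directions;*
2. *$iu_t+u_{x_1x_1}-u_{x_2x_2}=\pm|u|^4u$ on $\mathbb R^2$, and every quintic equation of indefinite signature.*

The sign of the nonlinearity is normalized by complex conjugation and a relabelling of the variables. Totz [T] asserts global well-posedness on $\mathbb R^2$ for all odd powers with indefinite signature. Part 2 contradicts that assertion for the quintic power.

The theorem does not cover the cubic equation in two dimensions, on $\mathbb R^2$ or $\mathbb T^2$. No stability of the singularity is claimed, so there is no conflict with the observed arrest of typical pulses.

**Method.** Let $U(\tau,x)$ be a log-log solution on $\mathbb R^d$, where $\tau$ is the time left before blow-up. We start from $U(T-t+h(z),x)$, where $h\ge0$ vanishes to infinite order on $E$. There are three steps.

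1. Modulo the time-translation mode, the linearized flow around $U$ grows more slowly than any power of $1/\tau$.
2. This estimate allows us to correct the ansatz to infinite order.
3. Nearly Gevrey regularity in $z$ makes the error small enough to overcome any transverse instability.

Space-dependent blow-up times have been used for ODE-type singularities [CMZ] and for anisotropic singularities of heat equations [MRS, CMR]. Integration from the singular time goes back to [M, BW]. The energy in Section 3 is modelled on the mixed energy–Morawetz functional of [RS].

## 2. Preliminaries

From now on $t$ denotes the time *remaining* before blow-up. With $f(u)=|u|^{p-1}u$ and $\Delta=\Delta_x$, we must solve
$$\mathcal R(u):=-i\partial_tu+\Delta u+\mathcal Pu+f(u)=0\qquad\text{for small } t>0 .$$
The function $f$ is a polynomial in $u,\bar u$. Its real-linear derivative $f'(u)$ is symmetric for $(g_1,g_2)=\operatorname{Re}\int g_1\bar g_2$. Functions of $x$ are radial unless stated otherwise.

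Let $H^k_\tau$ be $H^k(\mathbb R^d)$ with the norm $\|g\|_{k,\tau}=\|(1-\tau\Delta)^{k/2}g\|_{L^2}$. For $k\ge2$ and $t\le\tau$, scaling and Sobolev embedding give
$$\|g_1g_2\|_{k,\tau}\lesssim\tau^{-d/4}\|g_1\|_{k,\tau}\|g_2\|_{k,\tau},\qquad \|g_1g_2\|_{k,t}\lesssim\tau^{-d/4}\|g_1\|_{k+2,\tau}\|g_2\|_{k,t}. \tag{2.1}$$
Since $(p-1)d/4=1$, a product of $p$ factors costs $\tau^{-1}$.

For $0<\tau\le1$ put
$$L=L(\tau)=2+\log(1/\tau),\qquad [j]_\tau=L(\tau)^{j+1}j!\,.$$
Constants $C$ may depend on fixed Sobolev indices and exponents. They never depend on time or on the running derivative orders $j,\alpha$. Fix a nonincreasing Gevrey function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. Write $\Lambda=\frac d2+y\cdot\nabla$.

### The log-log solution

We use the following form of the Merle–Raphaël theory [MR1, MR2]. The pointwise bound (2.2) is that of the trapped regime of [PR]; see also [CR, F]. For $d=2$ this theory uses the spectral property verified, with numerical assistance, in [FMR].

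**Theorem A.** *There is a nonempty open set of radial $H^1(\mathbb R^d)$ data whose solutions of the focusing mass-critical equation blow up as follows. Let $\tau$ be the remaining time, so that $-i\partial_\tau U+\Delta U+f(U)=0$. For small $\tau$,*
$$U=\lambda^{-d/2}e^{i\gamma}v(s,x/\lambda),\qquad v=Q_b+\varepsilon,\qquad ds=-\lambda^{-2}d\tau .$$
*The parameters are $C^1$, with $0<b\to0$ and $\lambda^2\sim2\pi\tau/\log|\log\tau|$. For some $c>0$, with $\beta=-\lambda_s/\lambda$,*
$$\|\nabla\varepsilon\|_2+\|e^{-|y|}\varepsilon\|_2+|b_s|+|\beta-b|+|\gamma_s-1|\lesssim e^{-c/b}. \tag{2.2}$$
*The function $e^{ib|y|^2/4}Q_b$ is real and radial. For $|\alpha|\le2$, $e^{|y|/2}\partial^\alpha(Q_b-Q)\to0$ uniformly as $b\to0$. On $|y|\le1/b$,*
$$\Delta Q_b-Q_b+ib\Lambda Q_b+f(Q_b)=0. \tag{2.3}$$

By density and scaling, fix such a solution $U$ on $0<\tau\le1$ for which $U(1)$ has compactly supported Fourier transform. Then $U\in C^\infty((0,1];H^\infty)$. By (2.2), $\lambda^2/b\to0$ and $\partial_\tau(\lambda^2/b)\to2$. Hence
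$$\lambda^2\sim2b\tau,\qquad b^{-1}\lesssim L,\qquad \partial_s\log\tau=-(2+o(1))b. \tag{2.4}$$

Let $A_+=-\Delta+1-pQ^{p-1}$ and $A_-=-\Delta+1-Q^{p-1}$. On radial functions, $A_+$ is invertible from $H^2$ to $L^2$ and on the Schwartz class. Put $\rho=A_+^{-1}(|y|^2Q)$. We use the classical coercivity estimate [We] for radial $g=g_1+ig_2$:
$$(A_+g_1,g_1)+(A_-g_2,g_2)\ge c\|g\|_{H^1}^2-C\big[(g_1,Q)^2+(g_1,|y|^2Q)^2+(g_2,\rho)^2\big]. \tag{2.5}$$

### A profile that is smooth in $b$

Solve $\Delta R-R+\frac{b^2}4|y|^2R+R^p=0$ formally in powers of $b^2$, inverting $A_+$ at each order. Truncate the series to
$$R_b=Q+\sum_{j=1}^5b^{2j}R_j,\qquad R_1=\rho/4,$$
and set $\Theta=e^{-ib|y|^2/4}R_b$. Then $\Theta$ is smooth in $b$ with values in the Schwartz class. It solves (2.3) on $\mathbb R^d$ up to $b^{12}$ times another such function.

The function $D=\chi(b^{1/2}|y|)(e^{ib|y|^2/4}Q_b-R_b)$ satisfies $A_+D=o(1)D+O_{L^2}(b^{12})$. Inverting $A_+$ and using the decay of both profiles gives $\|Q_b-\Theta\|_{H^2}\lesssim b^{12}$.

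By mass conservation, $v$ is bounded in $H^1$. Put $\mu(s)=1+\|v(s)\|_{W^{1,4}}^4$. The local Strichartz theory gives $\int_s^{s+1}\mu\lesssim1$. Interpolation with (2.2) yields
$$\|\nabla(v-\Theta)\|_2+\|v-\Theta\|_{L^r}\lesssim b^{10}\quad(2<r<\infty),\qquad \|f'(v)-f'(\Theta)\|_{W^{1,3}}\lesssim b^{10}\mu. \tag{2.6}$$
Here we used that $W^{1,3}$ is an algebra. It also acts boundedly on $H^1$ by multiplication. Since $b$ varies slowly and tends to zero, for every $\delta>0$ and $s'<s$,
$$\int_{s'}^sb^{5/3}\mu\le C_\delta+\delta\int_{s'}^sb,\qquad \int_{s'}^sb\mu\lesssim1+\int_{s'}^sb. \tag{2.7}$$

## 3. The linearized flow

Let $\mathcal Lw=-i\partial_\tau w+\Delta w+f'(U)w$. Let $S(\tau,\tau')$ be the propagator of $\mathcal Lw=0$ from $\tau'$ to $\tau$.

**Proposition 3.** *Let $k\ge1$, $\delta>0$ and $0<\tau\le\tau'\le1$.*

- **(a)** $\|U(\tau)\|_{k,\tau}\lesssim L(\tau)^C$.
- **(b)** $\|S(\tau,\tau')w\|_{k,\tau}\lesssim L(\tau)^C(\tau'/\tau)^{1+\delta}\|w\|_{k,\tau'}$.
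- **(c)** $\|S(\tau',\tau)w\|_{k,\tau'}\lesssim L(\tau)^C(\tau'/\tau)^{C}\|w\|_{k,\tau}$. *This also holds for $k=0$.*
- **(d)** *There is a real-linear operator $\mathcal K$ on $C_c^\infty((0,1);H^\infty)$, independent of $k$ and $\delta$, such that $\mathcal L\mathcal KF=F$ and*
$$\|\mathcal KF(\tau)\|_{k,\tau}\lesssim\tau^{-\delta}\sup_\sigma\sigma\|F(\sigma)\|_{k,\sigma}.$$
*Near $\tau=1$, $\mathcal KF$ is a constant real multiple of $\partial_\tau U$.*

*Proof.* The estimates are routine on compact subintervals of $(0,1]$, so we work where $b$ is small. In Steps 1–5 we take $k=1$ and write $\|\cdot\|$ for the $H^1_y$ norm.

Put $w=\lambda^{-d/2}e^{i\gamma}g(s,x/\lambda)$. Then $\mathcal Lw=F$ becomes
$$g_s=i\big(\Delta g-\gamma_sg+f'(v)g\big)-\beta\Lambda g-iG,\qquad \|G\|\lesssim\lambda^2\|F\|_{1,\tau}. \tag{3.1}$$
Below, $\Lambda$ enters only through commutators and pairings with Schwartz functions. The identities can equally be computed in the $x$ variable, so no spatial decay of $g$ is needed.

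**Step 1: four moments.** Let $\mathcal M=\Delta-1+ib\Lambda+f'(\Theta)$, which is symmetric, and let $\mathcal A=i\mathcal M$. Define
$$\phi_1=i\Theta,\qquad\phi_2=\Lambda\Theta,\qquad\phi_3=i|y|^2\Theta,\qquad\phi_4=\frac{4\partial_b\Theta+\phi_3}{2b}.$$
These are Schwartz functions, smooth in $b$, and $\phi_4=\rho$ at $b=0$.

Apply $i$, $\Lambda+2$, $i|y|^2$ and $\partial_b$ to the equation for $\Theta$. Modulo Schwartz errors $O(b^{11})$, this gives
$$\mathcal A\phi_1=0,\qquad\mathcal A\phi_2=2\phi_1+2b\phi_2,\qquad\mathcal A\phi_3=-4\phi_2-2b\phi_3,\qquad\mathcal A\partial_b\Theta=\phi_2 .$$
Hence $\mathcal A\phi_4=-\phi_3+O(b^{10})$.

Set $\ell_j=\ell_j(g)=(g,i\phi_j)$, and note that $(\mathcal Ag,i\phi)=-(g,i\mathcal A\phi)$. By (3.1), (2.2) and the first bound in (2.6),
$$\ell_1'=0,\qquad\ell_2'=-2\ell_1-2b\ell_2,\qquad\ell_3'=4\ell_2+2b\ell_3,\qquad\ell_4'=\ell_3, \tag{3.2}$$
with errors $O(b^{10}\|g\|+\|G\|)$. Primes denote $s$-derivatives.

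**Step 2: an almost decreasing energy.** Let $\chi_b=\chi(b^{1/3}|y|)$ and $\Lambda_b=\chi_by\cdot\nabla+\frac12\operatorname{div}(\chi_by)$. Define
$$\mathcal M_b=\Delta-1+ib\Lambda_b+f'(\Theta),\qquad H=H(g)=-(\mathcal M_bg,g).$$
The term $b(i\Lambda_bg,g)$ is $O(b^{2/3})\|g\|^2$. So (2.5) gives
$$H\ge c\|g\|^2-C\sum_j\ell_j^2. \tag{3.3}$$

Equation (3.1) has the form
$$g_s=i\mathcal M_bg-Xg+O_{H^1}(b^{10}\mu\|g\|+\|G\|),$$
where $X=Y\cdot\nabla+\frac12\operatorname{div}Y$ and $Y=(\beta-b\chi_b)y$. The first term on the right preserves $H$. Therefore
$$H'=2(\mathcal M_bg,Xg)+O(b^9\mu\|g\|^2+\|G\|\|g\|).$$
We have $(g,Xg)=0$. Integration by parts gives
$$2(\Delta g,Xg)=-2\int DY(\nabla g,\nabla\bar g)+\frac12\int(\Delta\operatorname{div}Y)|g|^2,$$
$$2(f'(\Theta)g,Xg)=-\big((Y\cdot\nabla f'(\Theta))g,g\big),\qquad 2b(i\Lambda_bg,Xg)=b\beta\big(i[\Lambda_b,\Lambda]g,g\big).$$
These terms are estimated as follows.

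- Since $\chi\le1$ and $\chi'\le0$, the symmetric matrix $DY$ satisfies $(\beta-b)I\le DY\le CbI$.
- We have $\Delta\operatorname{div}Y=O(b^{5/3})$.
- Since $Y=(\beta-b)y$ on $|y|\le b^{-1/3}$, we have $Y\cdot\nabla f'(\Theta)=O(b^{10})$.
- The commutator $[\Lambda_b,\Lambda]$ is a first-order operator with coefficients $O(b^{-1/3})$.

Thus
$$-Cb\mu\|g\|^2-C\|G\|\|g\|\le H'\le Cb^{5/3}\mu\|g\|^2+C\|G\|\|g\|. \tag{3.4}$$

**Step 3: (b) and (c).** Put $q_j=b^{2j-9}\ell_j$ and $\mathcal E=H+|q|^2$. By (3.3),
$$\|g\|^2\lesssim\mathcal E\lesssim b^{-14}\|g\|^2,\qquad |q|^2\le(1+Cb^2)\mathcal E .$$
In the variables $q_j$, the off-diagonal coefficients of (3.2) are $O(b^2)$. Hence
$$\mathcal E'\le4bq_3^2+Cb^{5/3}\mu\mathcal E+Cb^{-7}\|G\|\sqrt{\mathcal E}. \tag{3.5}$$
When $G=0$ we also have $\mathcal E'\ge-Cb\mu\mathcal E$. Gronwall's inequality, (2.4) and (2.7) give (b) and (c) for $k=1$.

The flow preserves $(w_1,iw_2)$. By duality, (b) therefore gives (c) for $k=-1$. Interpolation gives (c) for $k=0$.

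**Step 4: the time-translation mode.** The function $\partial_\tau U$ solves $\mathcal Lw=0$. Its rescaled version is
$$\Phi=-i\lambda^{-2}(\Delta v+f(v))=-\lambda^{-2}\big(\phi_1+b\phi_2+O_{H^{-1}}(b^{10})\big).$$
Direct computation gives $\ell_j(\phi_1)=0$ for $j\le3$, $\ell_1(\phi_2)=\ell_2(\phi_2)=0$, and $\ell_3(\phi_2)=\|y\Theta\|_2^2$. So
$$|\ell_1(\Phi)|+|\ell_2(\Phi)|\lesssim b^{10}\lambda^{-2},\qquad|\ell_3(\Phi)|\approx b\lambda^{-2},\qquad|\ell_4(\Phi)|\lesssim\lambda^{-2}. \tag{3.6}$$

For a large constant $C_0$, the quantity $J=\lambda^4H(\Phi)+C_0$ dominates $c\lambda^4\|\Phi\|^2$. By (3.4),
$$J'\le-4\beta J+4C_0\beta+Cb^{5/3}\mu J .$$
By (2.7), $J$ is bounded. Thus $\|\Phi\|\lesssim\lambda^{-2}$. Elliptic regularity shows that $v$ is bounded in $H^3$. This proves (a) for $k\le3$, and it also gives
$$\|v-Q\|_{L^\infty}\to0. \tag{3.7}$$

**Step 5: (d).** Let $M=\sup\tau\|F\|_{1,\tau}$. Solve $\mathcal Lw_0=F$ with $w_0(1)=0$, and let $g_0$ be the rescaled solution. Put
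$$a=\ell_3(g_0)/\ell_3(\Phi),\qquad g=g_0-a\Phi .$$
Then $\ell_3(g)=0$, and $g$ solves (3.1) with the additional term $-a_s\Phi$. The third equation of (3.2) becomes
$$a_s\ell_3(\Phi)=4\ell_2(g)+O(b^{10}\|g\|+\|G\|).$$
By (3.6),
$$|a_\tau|=\lambda^{-2}|a_s|\lesssim b^4\sqrt{\mathcal E}+b^{-1}\|G\|. \tag{3.8}$$

Now $q_3\equiv0$. By (3.6) and $\|\Phi\|\lesssim\lambda^{-2}$, the additional term changes $\mathcal E'$ by $O(b^{-1}|a_\tau|\sqrt{\mathcal E})$. Therefore (3.5) holds *without its first term*:
$$\mathcal E'\le Cb^{5/3}\mu\mathcal E+Cb^{-7}\|G\|\sqrt{\mathcal E}.$$
We have $\|G\|\,ds\lesssim M|d\tau|/\tau$. So (2.7) gives $\sqrt{\mathcal E}\lesssim\tau^{-\delta}M$ for every $\delta>0$.

By (3.8), $a$ has a limit $a_*$ as $\tau\to0$, with $|a_*|\lesssim M$ and $|a-a_*|\lesssim\tau^{1-\delta}M$. Define
$$\mathcal KF=w_0-a_*\partial_\tau U .$$
Its rescaled version is $g+(a-a_*)\Phi$. This proves (d) for $k=1$.

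**Step 6: higher norms.** Let $k\ge2$, and assume (a) at the index $\max(k,3)$. Let $\mathcal Lw=F$ on $I=[\tau_1,\tau_2]$, with $w$ not necessarily radial. Let $\tau_*$ be either endpoint of $I$. We claim that
$$\sup_I\frac{\|w\|_{k,\tau}}{\tau^{k/2}}\lesssim L(\tau_1)^C\Big[\frac{\|w(\tau_*)\|_{k,\tau_*}}{\tau_*^{k/2}}+\sup_I\frac{\|w\|_{k-1,\tau}+\tau\|F\|_{k,\tau}}{\tau^{k/2}}\Big]. \tag{3.9}$$

Put $V=f'(U)$. For $|\alpha|=k-1$, the function $w_\alpha=\partial_x^\alpha w$ solves $\mathcal Lw_\alpha=F_\alpha:=\partial^\alpha F-[\partial^\alpha,V]w$. Hence
$$\partial_\tau\big(\|\nabla w_\alpha\|_2^2-(Vw_\alpha,w_\alpha)\big)=-2\big((\Delta+V)w_\alpha,iF_\alpha\big)-(V_\tau w_\alpha,w_\alpha).$$
The commutator and its gradient contain at most $k-1$ derivatives of $w$. Sobolev product estimates therefore give
$$\|F_\alpha\|_{1,\tau}\lesssim L^C\tau^{-(k+1)/2}\big(\|w\|_{k-1,\tau}+\tau\|F\|_{k,\tau}\big).$$
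Also $\|V_\tau\|_2\lesssim L^C\tau^{d/4-2}$ and $\|w_\alpha\|_4^2\lesssim\tau^{-d/4}\|w_\alpha\|_{1,\tau}\|w_\alpha\|_2$. So the right side of the identity is bounded by
$$L^C\tau^{-k-1}\|w\|_{k,\tau}\big(\|w\|_{k-1,\tau}+\tau\|F\|_{k,\tau}\big).$$
Finally, $|(Vw_\alpha,w_\alpha)|\lesssim L^C\tau^{-k}\|w\|_{k-1,\tau}^2$. Integrating from $\tau_*$ proves (3.9).

Apply (3.9) to $w=\partial_{x_i}U$ with $\tau_*=1$. It shows that (a) at an index $k\ge3$ implies (a) at $k+1$. Thus (a), and hence (3.9), holds for all $k$. Induction on $k$ using (3.9) now gives (b), (c) and (d). ∎

## 4. Derivatives in time

**Lemma 4.** *Let $k\ge2$ and $\delta>0$. The following hold for all $j\ge0$.*

- **(a)** $\|\partial_\tau^jU\|_{k,\tau}\le\tau^{-j}[j]_\tau^C$.
- **(b)** *Suppose $F$ is supported in $[\tau_1,1)$ and $\|\partial_\tau^jF\|_{k,\tau}\le M\tau^{-1-j}[j]_{\tau_1}^{C_0}$ for all $j$. Then*
$$\|\partial_\tau^j\mathcal KF\|_{k,\tau}\le M\tau_1^{-\delta}\tau^{-j}[j]_{\tau_1}^C\qquad(\tau\ge\tau_1).$$
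- **(c)** *There is $\kappa=\kappa(k)$ such that, for $0<t'\le t$, $h\ge0$ and $t+h\le1$,*
$$\|\partial_h^jS(t+h,t'+h)\|_{H^k_{t'}\to H^k_t}\le(t/t')^\kappa(t'+h)^{-j}[j]_{t'}^C .$$

*Proof.* Duhamel's formula and Proposition 3(b) give, uniformly in $j\ge2$,
$$\sup_{\tau\ge\tau_1}\tau^j\|w\|_{k,\tau}\lesssim L(\tau_1)^C\Big(\|w(1)\|_{H^k}+\sup_{\tau\ge\tau_1}\tau^{j+1}\|\mathcal Lw\|_{k,\tau}\Big). \tag{4.1}$$
For $j=1$ the same holds with an extra factor $\tau_1^{-\delta}$. We also use the elementary bound
$$\sum_{j_1+\dots+j_r=j}j_1!\cdots j_r!\le3^{r-1}j!. \tag{4.2}$$

(a) Put $U_j=\partial_\tau^jU/j!$. The equation gives
$$i(j+1)U_{j+1}=\Delta U_j+\sum_{j_1+\dots+j_p=j}U_{j_1}\bar U_{j_2}\cdots U_{j_p}.$$
Let $U(1)$ have Fourier support in $|\xi|\le R$. By induction, $U_j(1)$ has Fourier support in $|\xi|\le(1+(p-1)j)R$. The recursion and (4.2) then give $\|U_j(1)\|_{H^k}\le C^{j+1}j!$.

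Set $a_j=\sup_{\tau\ge\tau_1}\tau^j\|U_j\|_{k,\tau}$ and $B=L(\tau_1)^C$. Proposition 3(a) gives $a_0,a_1\le B$. For $j\ge2$, the expression $\mathcal LU_j$ involves only the $U_i$ with $i<j$. After enlarging $C$, (4.1) yields
$$a_j\le B^jj!+B\sum_{r=2}^p\ \sum_{\substack{j_1+\dots+j_r=j\\ j_i\ge1}}a_{j_1}\cdots a_{j_r}.$$
By (4.2) and induction, $a_j\le(C_pB)^{2j-1}j!$ for $j\ge1$. This proves (a).

By (a) and (2.1), multiplication by $\partial_\tau^if'(U)$ has norm at most $\tau^{-1-i}[i]_\tau^C$ on $H^k_t$ whenever $t\le\tau$. Parts (b) and (c) both reduce to the recursion
$$a_j\le[j]^C+L^C\sum_{i=1}^j\binom ji[i]^Ca_{j-i}, \tag{4.3}$$
with one fixed value of $L\ge2$. By induction, (4.3) implies $a_j\le[j]^{3C+2}$.

(b) Put $w=\mathcal KF$. Then
$$\mathcal L\partial_\tau^jw=\partial_\tau^jF-\sum_{i=1}^j\binom ji\big(\partial_\tau^if'(U)\big)\partial_\tau^{j-i}w .$$
Proposition 3(d) controls the case $j=0$. Together with (a), it also controls all the data at $\tau=1$. Hence (4.1) gives (4.3) for
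$$a_j=M^{-1}\tau_1^{2\delta}\sup_{\tau\ge\tau_1}\tau^j\|\partial_\tau^jw\|_{k,\tau}.$$
The loss $\tau_1^{-\delta}$ occurs only at $j=0$ and $j=1$. Rename $2\delta$ as $\delta$.

(c) Write $\tau=t+h$ and $\tau'=t'+h$, so that $\tau/\tau'\le t/t'$. We have
$$\|w\|_{k,t}\approx\|w\|_2+(t/\tau)^{k/2}\|w\|_{k,\tau}.$$
So the case $j=0$ follows from Proposition 3(c) at the indices $0$ and $k$.

For $j\ge1$, differentiate the equation $j$ times in $h$. The differentiated data vanish at $t=t'$. Use Duhamel's formula and $\int_{\tau'}^\infty\sigma^{-1-i}d\sigma\le\tau'^{-i}$. This gives (4.3) for $a_j=\sup_t(t'/t)^\kappa\tau'^j\|\partial_h^jS\|$. ∎

## 5. An approximate solution of infinite order

### 5.1 The delay function

Choose a Gevrey function $0\le\varphi\le1$ on $\mathbb R^m$ that has zero set $E$ and is constant outside a ball. To construct it, sum Gevrey bumps with rapidly decreasing coefficients and add a cutoff at infinity. Put
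$$\psi(r)=\sum_{i\in\mathbb Z}4^{-i}\big(1-\chi(4^ir)\big),\qquad h(z)=\exp\big(-1/\psi(\varphi(z))\big),$$
with $h=0$ on $E$. Then $\psi(r)\approx r$ and $h\le1/2$. Away from $E$, the function $h$ is locally constant outside the disjoint closed shells
$$\Sigma_i=\{4^{-i}\le\varphi\le2\cdot4^{-i}\}.$$

We use Faà di Bruno's formula in a crude form. An $n$-th derivative of a composition is a sum of at most $C^nn!$ terms, and in each term the derivatives on the inner function have total order $n$. Since $1/\varphi\approx L(h)$, for each real $\theta$ we obtain, away from $E$,
$$|\partial^\alpha h^\theta|\le h^\theta[|\alpha|]_h^C. \tag{5.1}$$
In particular,
$$|\partial^\alpha h|\le h^{1/2}[|\alpha|]_1^C,\qquad |\partial^\alpha h|\le\tau[|\alpha|]_\tau^C\quad\text{if }h/2\le\tau\le1. \tag{5.2}$$
The second bound follows from the first when $h\le\tau^2$, and from (5.1) otherwise. Thus $h$ is smooth and vanishes to infinite order on $E$.

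From now on, for $0<t\le1/2$,
$$\tau=t+h(z),\qquad u_0(t,x,z)=U(\tau,x).$$

### 5.2 Two ways to measure derivatives

Let $M=M(\tau,z)\ge0$. On a subset of $\{h/2\le\tau\le1\}$, write $g\in\mathcal G(M)$ if for each $k$ there is $C$ such that
$$\|\partial_\tau^j\partial_z^\alpha g(\tau,z)\|_{k,\tau}\le M\tau^{-j}[j+|\alpha|]_\tau^C\qquad\text{for all }j,\alpha .$$
In the coordinates $(\tau,z)$, the operator $\partial_{z_i}$ in $\mathcal P$ becomes $\partial_{z_i}+(\partial_ih)\partial_\tau$. The chain rule, Leibniz's rule, (2.1), (5.1), (5.2) and Lemma 4(a) give the following facts.

- The class is the same in the coordinates $(t,z)$ and $(\tau,z)$, and $\mathcal P$ preserves it.
- A product of $p$ factors from $\mathcal G(M_1),\dots,\mathcal G(M_p)$ lies in $\mathcal G(M_1\cdots M_p/\tau)$.
- Multiplication by $\chi(c\tau/h^\theta)$, with $c,\theta>0$, preserves the class. Indeed, $L(h)\approx L(\tau)$ wherever this cutoff varies.
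- $u_0\in\mathcal G(1)$ and $\mathcal Pu_0\in\mathcal G(h^{1/2}/\tau)$.

Next put $\omega_n=n!\exp(n\log^2(n+2))$. For integers $\nu\ge2$, define in the coordinates $(t,z)$
$$|g|_\nu(t,z)=\sum_{j\le\nu}\sum_\alpha\frac{\nu^{|\alpha|}}{\omega_{|\alpha|}}\,\tau^j\|\partial_t^j\partial_z^\alpha g(t,z)\|_{\nu,\tau}.$$
We have $\binom nl\omega_l\omega_{n-l}\le\omega_n$ and $\omega_{n+1}\lesssim2^n\omega_n$. Hence
$$|g_1g_2|_\nu\lesssim\tau^{-d/4}|g_1|_\nu|g_2|_\nu,\qquad|\partial_zg|_\nu\lesssim|g|_{2\nu}.$$
Moreover, for all $C,\nu$ and $\delta>0$,
$$\sum_\alpha\frac{\nu^{|\alpha|}[|\alpha|]_\tau^C}{\omega_{|\alpha|}}\lesssim\tau^{-\delta}. \tag{5.3}$$
Indeed, the terms with $|\alpha|\ge L^{1/3}$ have a bounded sum. The remaining terms contribute at most $\exp(C'L^{1/3}\log L)$. So $g\in\mathcal G(M)$ implies $|g|_\nu\lesssim M\tau^{-\delta}$.

**Proposition 5.** *There is a smooth function $u_a$ on $0<t\le1/2$, compactly supported in $z$, such that for all $\nu$ and $N$,*
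$$|u_a-u_0|_\nu\lesssim\tau^{1/2},\qquad|\mathcal R(u_a)|_\nu\lesssim t^N .$$

*Proof.* **Step 1: any finite order in $\tau$.** Fix $N\ge2$, and put $\eta=1/(2N+4)$ and $\delta=\eta/2$. Consider $z\notin E$ so close to $E$ that $2h^\eta<1$. We work in the coordinates $(\tau,z)$, on the window
$$h/2\le\tau\le2h^\eta .$$
On this window $L(\tau)\approx L(h)$, with constants depending on $N$. By (5.1), $\mathcal Pu_0\in\mathcal G(h/\tau)$ there.

The operator $\mathcal K$ acts in $(\tau,x)$ only, so it commutes with $z$-derivatives at fixed $\tau$. For $F$ supported in the window, Lemma 4(b) therefore gives
$$F\in\mathcal G(h^a/\tau)\ \Longrightarrow\ \mathcal KF\in\mathcal G(h^{a-\delta})\quad\text{on the window}. \tag{5.4}$$

For any correction $W$,
$$\mathcal R(u_0+W)=\mathcal LW+\mathcal P(u_0+W)+\mathcal N(W),\qquad \mathcal N(W)=f(U+W)-f(U)-f'(U)W .$$
Let $\chi_+=\chi(\tau/h^\eta)$ and $\chi_-=1-\chi(2\tau/h)$. Start with $W_0=0$, $F_0=\chi_+\mathcal Pu_0$ and $Z_0=(1-\chi_+)\mathcal Pu_0$. Define
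$$\begin{aligned}
w_n&=-\chi_+\mathcal K(\chi_-F_n),\qquad W_{n+1}=W_n+w_n,\\
F_{n+1}&=\mathcal Pw_n+\mathcal N(W_{n+1})-\mathcal N(W_n),\\
Z_{n+1}&=Z_n+(1-\chi_+)F_n+i(\partial_\tau\chi_+)\mathcal K(\chi_-F_n).
\end{aligned}$$
In the physical region $\tau\ge h$ we have $\chi_-=1$. By induction, in that region,
$$\mathcal R(u_0+W_n)=F_n+Z_n .$$

We claim that $F_n\in\mathcal G(h^{1+n\delta}/\tau)$. This holds for $n=0$. Assume it up to $n$. By (5.4), $w_n\in\mathcal G(h^{1+(n-1)\delta})$. Since $\tau\le2h^{2\delta}$ on the window,
$$\mathcal Pw_n\in\mathcal G(h^{1+(n+1)\delta}/\tau).$$
Each term of $\mathcal N(W_{n+1})-\mathcal N(W_n)$ contains $w_n$ and another factor from $\mathcal G(h^{1-\delta})$. It therefore lies in the same class. This proves the claim.

Furthermore, $Z_n\in\mathcal G(h^{1/2}/\tau)$. It is supported in $\tau\ge h^\eta$, where $h^{1/2}\le\tau^{N+2}$. After finitely many steps we thus obtain $W^{(N)}$, vanishing for $\tau\ge2h^\eta$, such that
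$$W^{(N)}\in\mathcal G(\tau^{3/4}),\qquad\mathcal R(u_0+W^{(N)})\in\mathcal G(\tau^{N+1}). \tag{5.5}$$
The construction is local in $z$, and $\mathcal Pu_0$ vanishes off the shells. So $W^{(N)}$ also vanishes off the shells.

**Step 2: infinite order in $\tau$.** By (5.3) and (5.5), there is a strictly increasing sequence $(i_N)$ with the following property. For $z\in\Sigma_i$ with $i\ge i_N$, the $N$-th window lies in $\tau\le1/N$, and on its physical part
$$|W^{(N)}|_N\le\tau^{1/2},\qquad|\mathcal R(u_0+W^{(N)})|_N\le\tau^N .$$
Beyond that window the residual is $\mathcal Pu_0$. There
$$|\mathcal Pu_0|_\nu\le C_\nu h^{1/2}\tau^{-2}\le C_\nu\tau^N,$$
with $C_\nu$ independent of $N$.

Set $W=W^{(N)}$ on the shells with $i_N\le i<i_{N+1}$, and $W=0$ elsewhere. This function is smooth for $t>0$, since locally in $t$ only finitely many shells contribute.

Let $u_1=\zeta(z)(u_0+W)$, where $\zeta$ is a compactly supported Gevrey function equal to $1$ near $E$. The variable $\tau$ is bounded below on any finite collection of shells, and also where $\zeta\ne1$. Therefore
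$$|u_1-u_0|_\nu\lesssim\tau^{1/2},\qquad|\mathcal R(u_1)|_\nu\lesssim\tau^N\qquad\text{for all }\nu,N. \tag{5.6}$$

**Step 3: infinite order in $t$.** Let $\mathcal F$ be the Fréchet space of smooth functions $c(x,z)$, supported in $z\in\operatorname{supp}\zeta$, such that for every $\nu$,
$$\sum_\alpha\frac{\nu^{|\alpha|}}{\omega_{|\alpha|}}\|\partial_z^\alpha c(\cdot,z)\|_{H^\nu}\le C_\nu h(z)^\nu .$$
For $z\notin E$, the function $u_1$ is smooth up to $t=0$. By (5.6), the Taylor coefficients of $\mathcal R(u_1)$ at $t=0$, extended by zero on $E$, lie in $\mathcal F$. The Taylor coefficients of $u_1$ obey the same kind of bound with negative powers of $h$. Multiplication by them therefore preserves $\mathcal F$.

Now solve $\mathcal R(u_1+\sum_{n\ge1}t^nc_n)=0$ as a formal power series in $t$. The coefficient of $t^n$ determines $c_{n+1}$ from $c_1,\dots,c_n$. By the preceding remarks, every $c_n$ lies in $\mathcal F$.

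Borel's lemma for Fréchet spaces gives $w\in C^\infty([0,1/2];\mathcal F)$ with these Taylor coefficients. Put $u_a=u_1+w$. Then $u_a$ still satisfies (5.6), and $\mathcal R(u_a)$ vanishes to infinite order at $t=0$ for $z\notin E$.

For $t\ge h(z)$ we have $\tau\le2t$, so (5.6) gives $|\mathcal R(u_a)|_\nu\lesssim t^N$. For $t\le h(z)$, the same bound follows from Taylor's formula, because (5.6) bounds all $t$-derivatives of the residual uniformly. ∎

## 6. The exact solution

Fix an integer $k\ge k_0:=m+2$. Let $Y_t=H^k(\mathbb R^m_z;H^k_t)$, and put
$$\|g\|_{G_t}=\sum_\alpha\omega_{|\alpha|}^{-1}\|\partial_z^\alpha g\|_{Y_t}.$$
In either norm, a product of two factors costs $Ct^{-d/4}$.

By Leibniz's rule, an operator-valued multiplier $B(z)$ acts on the spaces $G_t$ with norm at most
$$C\sup_z\sum_\alpha\nu^{|\alpha|}\omega_{|\alpha|}^{-1}\|\partial^\alpha B(z)\|$$
for some $\nu=\nu(k)$. Compose Lemma 4(c) with $h(z)$, and use (5.2) and (5.3). For every $\delta>0$ this gives
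$$\|S(t+h,t'+h)\|_{G_{t'}\to G_t}\lesssim t'^{-\delta}(t/t')^\kappa\qquad(t'\le t). \tag{6.1}$$
Proposition 5 and (2.1) give, for every $N$,
$$\|f'(u_a)-f'(u_0)\|_{G_t\to G_t}\lesssim t^{-1/2-\delta},\qquad\|u_a\|_{G_t}\lesssim t^{-\delta},\qquad\|\mathcal R(u_a)\|_{G_t}\lesssim t^N. \tag{6.2}$$

### 6.1 Truncated transverse dispersion

Let $\Pi_t=\chi(t^{1/4}|D_z|)$. Then $\|\mathcal P\Pi_t\|_{G_t\to G_t}\lesssim t^{-1/2}$. We solve
$$r(t)=-i\int_0^tS(t+h,t'+h)\,\Psi(r)(t')\,dt',$$
where
$$\Psi(r)=\mathcal R(u_a)+\mathcal P\Pi_tr+f(u_a+r)-f(u_a)-f'(u_0)r .$$

Fix $N\ge k+\kappa+2$ and $\delta=1/8$. Consider the set of functions with $\|r(t)\|_{G_t}\le t^N$ on $(0,t_1]$. On this set, (6.2) gives
$$\|\Psi(r)\|_{G_t}\lesssim t^{N-1/2-\delta}+t^{2N-1-\delta}\lesssim t^{N-1/2-\delta}.$$
By (6.1), the integral has norm $O(t^{N+1/4})$. Differences obey the same estimate. So the map is a contraction for every sufficiently small $t_1$.

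Let $r$ be the fixed point and $u_b=u_a+r$. By construction,
$$\mathcal R(u_b)=\mathcal P(1-\Pi_t)r .$$
For every $n\ge2$, it follows that
$$\|\mathcal R(u_b)\|_{Y_t}\le C^nt^{(n-2)/4}\omega_n\|r\|_{G_t}.$$
Take $n=\lceil L(t)^B\rceil$. Since $\log\omega_n\lesssim n\log^2n$, we obtain
$$\|\mathcal R(u_b)\|_{Y_t}\lesssim_B\exp\big(-L(t)^B\big)\qquad\text{for every }B\geq 1. \tag{6.3}$$
Also $\|u_b\|_{Y_t}\lesssim L(t)^C$. This follows from $u_0\in\mathcal G(1)$, Proposition 5, and the compact $z$-support of $u_a$.

### 6.2 Removing the last error

We now solve, with zero data at $t=0$,
$$(-i\partial_t+\Delta+\mathcal P)\tilde r=-\mathcal R(u_b)-\big(f(u_b+\tilde r)-f(u_b)\big).$$
The free propagator is a Fourier multiplier of modulus one, whatever the signature of $\mathcal P$. So it maps $Y_{t'}$ to $Y_t$ with norm at most $(t/t')^{k/2}$. On the unit ball of $Y_t$, the right side is Lipschitz in $\tilde r$ with constant $O(t^{-1}L(t)^{C_1})$, for some $C_1=C_1(k)$.

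Choose $B\ge C_1+2$. Taking $L(t')$ as the variable of integration, we find
$$\int_0^t\Big(\frac t{t'}\Big)^{k/2}L(t')^{C_1}e^{-L(t')^B}\frac{dt'}{t'}\lesssim L(t)^{-1}e^{-L(t)^B}.$$
Together with (6.3), this shows that Duhamel's map is a contraction on the set $\|\tilde r(t)\|_{Y_t}\le e^{-L(t)^B}$, over a short interval $(0,t_k]$. Thus
$$u=u_a+r+\tilde r$$
solves $\mathcal R(u)=0$ on $(0,t_k]$.

### 6.3 Proof of Theorem 1

**Smoothness.** The function $u_a$ does not depend on $k$. Choose $N$ and $B$ increasing with $k$. Near $t=0$, the fixed points for the index $k$ then lie in the sets used for the index $k_0$. By uniqueness, they coincide there with the fixed points for $k_0$.

So the solution constructed for $k_0$ belongs to $H^k(\mathbb R^{d+m})$ near $t=0$, for each $k$. It is bounded in $L^\infty$ on compact subintervals of $(0,t_{k_0}]$. Persistence of regularity and the equation give $u\in C^\infty((0,t_{k_0}];H^\infty)$.

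**Blow-up.** Recall that $d\le2$. Proposition 5, the bounds on $r$ and $\tilde r$, and Sobolev embedding give
$$\sup_{t,z}\Big(\|(u-u_0)(t,\cdot,z)\|_{L^\infty_x}+\|\nabla_x(u-u_0)(t,\cdot,z)\|_{L^2_x}\Big)<\infty. \tag{6.4}$$
By (3.7) and Theorem A,
$$\|U(\tau)\|_{L^\infty}\sim Q(0)\Big(\frac{\log|\log\tau|}{2\pi\tau}\Big)^{d/4},\qquad\|\nabla U(\tau)\|_2^2\gtrsim\tau^{-1}.$$
We have $\tau=t+h(z)\ge t$, with equality exactly on $E$. So (6.4) gives both the $L^\infty$ asymptotics and the statement about $E$.

Since $\varphi$ is Lipschitz, the set $\{h\le t\}$ contains a ball of radius $c/L(t)$. Integrating over that ball gives
$$\|\nabla u(t)\|_2^2\gtrsim t^{-1}L(t)^{-m}.$$
Finally, set $T=t_{k_0}$ and replace $t$ by $T-t$. This proves Theorem 1. ∎
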